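\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{distribution}{Distribution}

\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathbb{I}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\rS}{\mathsf{S}}
\newcommand{\rX}{\mathsf{X}}
\newcommand{\rY}{\mathsf{Y}}
\newcommand{\rR}{\mathsf{R}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}

\title{A Distributed Triangle is Hard to Tell from a Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Triangle detection in the CONGEST model asks the vertices of an $n$-vertex network, which may send $O(\log n)$ bits across each edge per round, to report whether the network contains a triangle. Assadi and Sundaresan showed by a long round elimination argument that this takes $\Omega(\log\log n)$ rounds, even with randomization.

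\medskip
We give a short, self-contained proof of their theorem. The same proof yields the stronger bound of $\Omega(\log n/\log\log n)$ rounds.

\medskip
The proof uses no round elimination and no recursive distribution. Its hard inputs are a regular tree and a triangle with regular trees attached. We express the law of the transcripts on the triangle through their law on the tree, and control the resulting product by two applications of the chain rule.
\end{abstract}

\section{Introduction}

In distributed triangle detection, each vertex of an $n$-vertex graph is a player who starts out knowing only its neighbors. In every round of the CONGEST model~\cite{Pel00}, a player may send $O(\log n)$ bits to each neighbor. At the end, some player must output \emph{Yes} if the graph has a triangle, and no player may do so otherwise. One round would suffice with unbounded messages, so the whole difficulty lies in the bandwidth. The known bounds are far apart (see~\cite{CH22} for a survey):
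\begin{itemize}
\item The first sublinear algorithm is due to Izumi and Le Gall~\cite{IL17}, and the fastest known takes $\widetilde O(n^{1/3})$ rounds~\cite{CPSZ21}.
\item One-round protocols were ruled out in~\cite{ACKL20,FGKO18}. Assadi and Sundaresan~\cite{AS25} then proved that $\Omega(\log\log n)$ rounds are needed. To our knowledge, theirs is still the best lower bound (see, e.g.,~\cite{CE26}) and the only proof of a super-constant one.
\end{itemize}
We give a much shorter proof, which also gives a larger bound.

\begin{result}\label{res:main}
Every deterministic or randomized CONGEST protocol that solves triangle detection on $n$-vertex graphs with probability at least $15/16$ uses $\Omega(\log n/\log\log n)$ rounds.
\end{result}

The formal theorem of~\cite{AS25} is a tradeoff: on some distribution of tripartite graphs, $r$ rounds require bandwidth $n^{1/(2\cdot 34^r)}/480^2$. Our Theorem~\ref{thm:main} is a tradeoff with exponent $1/(4r+4)$. Appendix~\ref{app:ext} deduces their statement from it, with their constants, and also replaces $15/16$ by any constant above $1/2$.

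\paragraph{Technical perspective.}
The proof in~\cite{AS25} removes one round at a time. To do so it needs a model with auxiliary channels, a recursive input distribution, three families of decoy neighbors, a simulation protocol, and a chain of hybrid distributions. We need none of these. We treat everything that ever crosses an edge as a single random variable, and the number of rounds only determines its entropy and the depth of our trees.

\paragraph{Our techniques.}
We show that a corner of a triangle with trees attached sees almost the same transcripts as a vertex of a regular tree. There are three steps. First, the transcripts on two edges at a vertex of the tree are nearly independent given the transcripts on a few other edges there, which we call the \emph{signature} of the vertex. Second, adjacent vertices of the tree have nearly independent signatures. Third, a product formula transfers both facts from the tree to the triangle. Only textbook facts of information theory are used without proof.

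\paragraph{Barriers for improvement.}
A polynomial lower bound would imply new circuit lower bounds~\cite{EFFKO22}, and~\cite{AS25} propose $\Omega(\log n)$ as the realistic goal. Result~\ref{res:main} is within a factor $\log\log n$ of that goal. Our instances cannot remove this factor: they have degree $d$ and about $d^{r+1}$ vertices, and $d$ rounds suffice to exchange neighbor lists.

\subsection{Related Work}

\paragraph{Lower bounds for triangles.}
Hiding the edges of a triangle among many other edges goes back to~\cite{ACKL20,FGKO18}. These papers also use cut-and-paste arguments, to turn triangles into $6$-cycles. The instances of~\cite{AS25} are, like ours, at most one triangle with trees attached. The idea of decorrelating the messages of a vertex by revealing some of its other messages also comes from~\cite{AS25}, where it is applied to one round at a time.

\paragraph{Pinning.}
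Our first step (Lemma~\ref{lem:pin}) is the exchangeable case of the pinning lemma of Montanari~\cite{Mon08} and Raghavendra and Tan~\cite{RT12}. Pinning is used to obtain tree-like product formulas in the study of random factor graphs~\cite{CP19}, and our third step is similar in spirit.

\paragraph{Entropy inequalities on trees.}
Our second step (Lemma~\ref{lem:edge}) is a variant of the edge--vertex entropy inequality for factors of i.i.d.\ processes~\cite{Bow10,BS18}. We prove it by the method of Cs\'oka, Harangi and Vir\'ag~\cite{CHV20}, who reveal the random seeds in turn; we use a fixed order in place of their random one. What is new here is the use of these two tools on whole transcripts and the transfer from the tree to the triangle.

\section{Preliminaries}

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$ and take logarithms in base $2$. Random variables are set in sans-serif, and $\HH$ and $\II$ denote entropy and mutual information. Appendix~\ref{app:info} lists the standard facts we use. For $x\ge0$ we write $\hat x=\min\{1,x\}$.

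\subsection{Model of Communication}

A \textbf{network} is a graph whose vertices have the distinct identities $1,\dots,n$. A vertex knows $n$, its own identity, and those of its neighbors. In each of $r$ rounds it sends each neighbor a string of at most $B$ bits, where $B$ is the \textbf{bandwidth}. The protocol outputs \emph{Yes} if any vertex does, whether or not that vertex lies in a triangle. Randomized protocols may use private and shared randomness.

\paragraph{Random labels.}
In the analysis, we run a deterministic protocol on a fixed graph of bounded degree, possibly infinite. Its vertices get \emph{independent} uniform \textbf{labels} from $[n]$, which serve as identities. Labels may repeat, so we extend the protocol. A vertex that sees a repeated label among itself and its neighbors sends empty messages and outputs \emph{No}. On any other history that cannot occur in a network, we fix its behavior arbitrarily, within the bandwidth. A vertex acts only on the labels and messages it sees, which gives two properties:
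\begin{itemize}
\item \emph{Symmetry:} the run commutes with automorphisms of the graph, and the law of the labels is invariant under them.
\item \emph{Locality:} what $v$ sends in round $t$ is determined by the labeled ball of radius $t$ around $v$. So all messages to and from $v$ are determined by the labeled ball of radius $r+1$.
\end{itemize}

\paragraph{Transcripts.}
The \textbf{transcript} $\rY_{uv}$ of an edge consists of the labels of $u$ and $v$ and all messages between them, as seen from $u$. We write $\bar y$ for the transcript $y$ seen from the other end, so $\rY_{vu}=\bar\rY_{uv}$. There are fewer than $2^{B+1}$ possible messages, hence
\[
\HH(\rY_{uv})\le L:=2r(B+1)+2\log n .
\]

Suppose we split the graph into parts and prescribe a transcript for each edge between different parts. To run a part \textbf{in isolation} is to feed it the outside labels and incoming messages listed in the prescription. The part is \textbf{consistent} if its own labels and outgoing messages on these edges are also as prescribed. The next fact is the rectangle property of communication protocols~\cite{KN97}.

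\begin{fact}[Cut and paste]\label{fact:cut}
The true run has the prescribed transcripts if and only if every part is consistent, and in that case it agrees with the isolated runs. The isolated runs are independent.
\end{fact}
\begin{proof}
If the true run has the prescribed transcripts, each part receives exactly what it is fed in isolation, so the runs agree and the part is consistent. Conversely, let every part be consistent, so that the labels are as prescribed. If the runs agree before round $t$, the same messages are sent in round $t$, and by consistency those between parts are the ones fed in isolation. So the runs agree by induction. Finally, an isolated run depends only on the labels in its own part.
\end{proof}

\section{Technical Overview}

This section is informal, and the proofs do not rely on it.

\subsection{Background: Round Elimination}

In~\cite{AS25}, an instance for $r-1$ rounds is hidden inside a polynomially larger instance for $r$ rounds, and the players sample the first round of messages without communicating. Most of the work goes into deciding who samples which message, and conditioned on what. The polynomial growth at each step is what limits the bound to $\log\log n$.

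\subsection{Our Approach}

We never ask the players to sample anything. Let $p$ denote the law of the transcripts on one edge, or on two adjacent edges, of the $d$-regular tree. On a triangle $abc$ with trees attached, cut and paste gives the three transcripts the probability
\[
\frac{p(y_{ab},y_{ac})\;p(y_{bc},y_{ba})\;p(y_{ca},y_{cb})}{p(y_{ab})\;p(y_{bc})\;p(y_{ca})}
\]
whenever the denominator is nonzero. If adjacent transcripts in the tree were independent, this would be a product distribution, and every corner would see exactly what it sees in the tree.

They are not independent, because a vertex can tell all its neighbors the same thing. But whatever it tells many neighbors can be read off a few of its other edges. So we condition on those edges, which form its signature. The formula then gains one more factor per edge, measuring the correlation between the signatures at its ends. This correlation is also small, since a signature has far fewer than $d$ bits and cannot say much about each of $d$ neighbors.

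Thus the law on the triangle is a reference distribution times six ratios, each close to $1$ on average. Rare large values of these ratios do no harm. The law has total mass $1$, so it is enough to bound it from below, and for that we may cap every ratio at $1$.

\section{The Hard Distribution and its Properties}

The following theorem is the formal version of Result~\ref{res:main}.

\begin{theorem}\label{thm:main}
For all integers $n,r\ge1$ there is a distribution $\mathcal G_{n,r}$ on $n$-vertex networks such that every deterministic $r$-round protocol with bandwidth $B$ and success probability at least $15/16$ on $\mathcal G_{n,r}$ satisfies
\[
r(B+1)+\log n\;\ge\;10^{-4}\cdot n^{1/(4r+4)} .
\]
\end{theorem}

\begin{proof}[Proof of Result~\ref{res:main}]
By averaging, we can fix all the randomness of the protocol and keep success probability $15/16$ on $\mathcal G_{n,r}$. We may assume $1\le r\le\log n$. With $B=O(\log n)$, Theorem~\ref{thm:main} gives $n^{1/(4r+4)}=O(\log^2n)$, that is, $r=\Omega(\log n/\log\log n)$.
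\end{proof}

\subsection{The Distribution}

Set
\[
K=\left\lfloor \tfrac12\, n^{1/(4r+4)}\right\rfloor,\qquad d=K^2,\qquad \eps=\sqrt{L/K}.
\]
If $K<2$, the inequality of Theorem~\ref{thm:main} is trivial, so assume $K\ge2$. Let $T$ be the infinite $d$-regular tree, with a marked vertex $a$ and two marked neighbors $b,c$ of $a$. Let $T^\triangle$ be the infinite $d$-regular graph obtained from a triangle $abc$ by attaching trees to its corners. Let $G_\no$ be the ball of radius $r+1$ around $a$ in $T$, and let $G_\yes$ be the ball of radius $r+1$ around $\{a,b,c\}$ in $T^\triangle$.

\begin{distribution}[$\mathcal G_{n,r}$]\label{dist:hard}
Pick $G_\yes$ or $G_\no$, each with probability $1/2$. Add isolated vertices to reach $n$ vertices, and assign the identities by a uniformly random bijection.
\end{distribution}

Both graphs have at most $3d^{r+1}\le3\sqrt n/16$ vertices. So on either of them, independent labels contain a repetition with probability at most $9/512<1/32$.

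\subsection{Proof of Theorem~\ref{thm:main} Assuming Indistinguishability}

Fix a deterministic $r$-round protocol with bandwidth $B$. Section~\ref{sec:ind} proves the following lemma.

\begin{lemma}[``A corner of the triangle looks like a vertex of the tree'']\label{lem:main}
With independent labels, the laws of $(\rY_{ab},\rY_{ac})$ in $T^\triangle$ and in $T$ are within total variation distance $6\eps$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha_\yes$ and $\alpha_\no$ be the probabilities that the protocol outputs \emph{Yes} on $G_\yes$ and on $G_\no$, with independent labels. Let $F$ be the component of $a$ after deleting $ab$ and $ac$. It is the same rooted tree in both graphs. By Fact~\ref{fact:cut}, the probability that some vertex of $F$ outputs \emph{Yes}, given $(\rY_{ab},\rY_{ac})$, is the same in both graphs: it is the probability of this event in the isolated run of $F$, given consistency. By locality, $(\rY_{ab},\rY_{ac})$ has the same law in $G_\yes$ as in $T^\triangle$, and the same law in $G_\no$ as in $T$. So by Lemma~\ref{lem:main}, some vertex of $F$ outputs \emph{Yes} in $G_\yes$ with probability at most $\alpha_\no+6\eps$. Three symmetric copies of $F$ cover $G_\yes$, hence
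\begin{equation}\label{eq:alpha}
\alpha_\yes\le3\alpha_\no+18\eps .
\end{equation}

Now let $e_\yes$ and $e_\no$ be the error probabilities on the two halves of $\mathcal G_{n,r}$, so that $e_\yes+e_\no\le1/8$. No identity outputs \emph{Yes} when it is isolated, since that would give $e_\no\ge 13/16$. Also, independent labels conditioned on being distinct are distributed as the identities in Distribution~\ref{dist:hard}. Therefore $\alpha_\yes\ge1-e_\yes-1/32$ and $\alpha_\no\le e_\no+1/32$, and \eqref{eq:alpha} gives
\[
18\eps\;\ge\;1-(e_\yes+3e_\no)-\tfrac18\;\ge\;\tfrac12 .
\]
This says $L\ge K/1296$. As $K\ge n^{1/(4r+4)}/3$, we conclude that $L/2\ge10^{-4}\,n^{1/(4r+4)}$.
\end{proof}

\section{Indistinguishability: Analysis}\label{sec:ind}

Throughout this section, the labels are independent.

\subsection{Setting up: Signatures}

Let $0\le k<K$. In both $T$ and $T^\triangle$, choose for each $v\in\{a,b,c\}$ some $k$ neighbors $u_1,\dots,u_k$ outside $\{a,b,c\}$, and call them \textbf{pinned}. This is possible because $k\le d-2$, and by symmetry the choice does not matter. The \textbf{signature} of $v$ is
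\[
\rS_v=(\rY_{vu_1},\dots,\rY_{vu_k}).
\]
We need two lemmas, both about the tree alone.

\begin{lemma}[``Two edges are nearly independent given a signature'']\label{lem:pin}
For some $0\le k<K$, we have $\II(\rY_{ab};\rY_{ac}\mid\rS_a)\le L/K$ in $T$.
\end{lemma}

\begin{lemma}[``Adjacent signatures are nearly independent'']\label{lem:edge}
For every $0\le k<K$, we have $\II(\rS_a;\rS_b)\le2L/K$ in $T$.
\end{lemma}

We prove them in Sections~\ref{sec:pin} and~\ref{sec:edge}, after deriving Lemma~\ref{lem:main} from them.

\subsection{Proof of Lemma~\ref{lem:main}}

Fix $k$ as in Lemma~\ref{lem:pin}.

\paragraph{The tree.}
In $T$, define
\[
p(s,y,z)=\Pr[\rS_a=s,\ \rY_{ab}=y,\ \rY_{ac}=z],\qquad
q(s,y,t)=\Pr[\rS_a=s,\ \rY_{ab}=y,\ \rS_b=t].
\]
By symmetry, $p(s,y,z)=p(s,z,y)$ and $q(s,y,t)=q(t,\bar y,s)$. We write $p(s)$, $p(s,y)$ and $q(s,t)$ for the marginals, and note that $p(s,y)=\sum_tq(s,y,t)$. We write $q(y\mid s,t)$ for the conditional law, taken to be an arbitrary distribution when $q(s,t)=0$. With the convention $0/0=0$, set
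\[
p^\perp(s,y,z)=\frac{p(s,y)\,p(s,z)}{p(s)},\qquad
\rho(s,y,z)=\frac{p(s,y,z)}{p^\perp(s,y,z)},\qquad
\omega(s,t)=\frac{q(s,t)}{p(s)\,p(t)} .
\]
By Pinsker's inequality (Fact~\ref{fact:pinsker}), Lemmas~\ref{lem:pin} and~\ref{lem:edge} give
\begin{equation}\label{eq:close}
\sum_{s,y,z}p^\perp(s,y,z)\,\bigl(1-\hat\rho(s,y,z)\bigr)\le\eps,\qquad
\sum_{s,t}p(s)\,p(t)\,\bigl(1-\hat\omega(s,t)\bigr)\le\eps .
\end{equation}

\paragraph{The triangle.}
Let $P$ be the law of $(\rS_a,\rS_b,\rS_c,\rY_{ab},\rY_{bc},\rY_{ca})$ in $T^\triangle$. We denote a value of this tuple by $x=(s_a,s_b,s_c,y_{ab},y_{bc},y_{ca})$ and put $y_{vu}=\bar y_{uv}$. We compare $P$ with the distribution that draws three independent signatures and then fills in each edge separately:
\[
Q(x)=p(s_a)\,p(s_b)\,p(s_c)\cdot q(y_{ab}\mid s_a,s_b)\,q(y_{bc}\mid s_b,s_c)\,q(y_{ca}\mid s_c,s_a).
\]
Abbreviate $\omega_{ab}=\omega(s_a,s_b)$ and $\rho_a=\rho(s_a,y_{ab},y_{ac})$. Define $\omega_{bc},\omega_{ca},\rho_b,\rho_c$ by rotating $a\to b\to c\to a$.

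\begin{claim}\label{clm:product}
For every $x$, we have $P(x)\ge Q(x)\cdot\omega_{ab}\,\omega_{bc}\,\omega_{ca}\cdot\rho_a\,\rho_b\,\rho_c$.
\end{claim}
\begin{proof}
Consider the component of $a$ in $T$ after deleting $ab$ and $ac$. Let $g(s,y,z)$ be the probability that, when run in isolation with prescribed transcripts $y$ and $z$, it is consistent and its root has signature $s$. Define $h(s,y)$ in the same way for the component of $a$ after deleting only $ab$, and let $h(y)=\sum_sh(s,y)$. Every part that arises below is a copy of one of these two rooted trees, so Fact~\ref{fact:cut} gives
\begin{gather*}
p(s,y,z)=g(s,y,z)\,h(\bar y)\,h(\bar z),\qquad
p(s,y)=h(s,y)\,h(\bar y),\qquad
q(s,y,t)=h(s,y)\,h(t,\bar y),\\
P(x)=g(s_a,y_{ab},y_{ac})\;g(s_b,y_{bc},y_{ba})\;g(s_c,y_{ca},y_{cb}).
\end{gather*}
We may assume the right side of the claim is positive. Then no denominator vanishes, and
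\[
q(y\mid s,t)\,\omega(s,t)=\frac{h(s,y)\,h(t,\bar y)}{p(s)\,p(t)},\qquad\quad
p(s)\,\rho(s,y,z)=\frac{p(s)^2\,g(s,y,z)}{h(s,y)\,h(s,z)} .
\]
Multiply the first identity over the three edges and the second over the three corners. The left sides multiply to the right side of the claim. On the right, all factors $h$ and $p$ cancel, leaving $P(x)$.
\end{proof}

\begin{claim}\label{clm:marginal}
The marginal of $Q\,\omega_{ab}\,\omega_{ca}$ on $(s_a,y_{ab},y_{ac})$ is $p^\perp$. Hence that of $Q\,\omega_{ab}\,\omega_{ca}\,\rho_a$ is $p$.
\end{claim}
\begin{proof}
Summing over $y_{bc}$ leaves $q(s_a,y_{ab},s_b)\,q(s_a,y_{ac},s_c)/p(s_a)$. Now sum over $s_b$ and $s_c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Cap all six ratios at $1$, and let
\[
M=Q\cdot\hat\omega_{ab}\,\hat\omega_{bc}\,\hat\omega_{ca}\cdot\hat\rho_a\,\hat\rho_b\,\hat\rho_c .
\]
Then $M\le P$ by Claim~\ref{clm:product}, and clearly $M\le Q\,\omega_{ab}\,\omega_{ca}\,\rho_a$. By Claim~\ref{clm:marginal}, the marginal of $M$ on $(s_a,y_{ab},y_{ac})$ therefore lies below the law of $(\rS_a,\rY_{ab},\rY_{ac})$ in both $T^\triangle$ and $T$. So the distance between these two laws is at most $1-\sum_xM(x)$.

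To bound this, put $W=\hat\omega_{ab}\,\hat\omega_{bc}\,\hat\omega_{ca}$. Numbers in $[0,1]$ satisfy $1-\prod_i\lambda_i\le\sum_i(1-\lambda_i)$, so
\[
1-\sum_xM(x)=\EE_Q\bigl[(1-W)+W(1-\hat\rho_a\hat\rho_b\hat\rho_c)\bigr]
\le\sum_{e\in\{ab,bc,ca\}}\EE_Q[1-\hat\omega_e]+\sum_{v\in\{a,b,c\}}\EE_Q\bigl[W(1-\hat\rho_v)\bigr].
\]
The signatures are independent under $Q$, so each term of the first sum is at most $\eps$ by \eqref{eq:close}. In the second sum, $W\le\omega_{ab}\,\omega_{ca}$, so the term for $a$ is at most $\eps$ by Claim~\ref{clm:marginal} and \eqref{eq:close}. The terms for $b$ and $c$ follow by rotation. The total is at most $6\eps$.
\end{proof}

\subsection{Two Edges at a Vertex are Nearly Independent}\label{sec:pin}

\begin{proof}[Proof of Lemma~\ref{lem:pin}]
Let $\rY_1,\dots,\rY_d$ be the transcripts on the edges at $a$, as seen from $a$. By the chain rule,
\[
L\;\ge\;\II(\rY_d;\rY_1,\dots,\rY_K)\;=\;\sum_{k=0}^{K-1}\II(\rY_d;\rY_{k+1}\mid\rY_1,\dots,\rY_k).
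\]
So some term is at most $L/K$. The $\rY_i$ are exchangeable by symmetry, and $K<d$. Hence the term with index $k$ equals $\II(\rY_{ab};\rY_{ac}\mid\rS_a)$ for signatures of length $k$.
\end{proof}

\subsection{Adjacent Signatures are Nearly Independent}\label{sec:edge}

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
The edge $ab$ splits $T$ into two sides. Let $\rX^a_j$ be the labels on the side of $a$ at distance $j$ from $a$, and define $\rX^b_j$ likewise. Let $\rX_{<j}$ collect all $\rX^a_i$ and $\rX^b_i$ with $i<j$. Reveal the labels in the order $\rX^a_0,\rX^b_0,\rX^a_1,\rX^b_1,\dots$. By locality, finitely many of these determine $\rS_a$ and $\rS_b$. So for $\rS$ equal to $\rS_a$, $\rS_b$, or the pair $(\rS_a,\rS_b)$, the chain rule gives
\[
\HH(\rS)=\sum_{j\ge0}\II(\rS;\rX^a_j\mid\rX_{<j})+\sum_{j\ge0}\II(\rS;\rX^b_j\mid\rX_{<j},\rX^a_j).
\]
For the pair, the first sum is at least that for $\rS_a$, and the second is at least that for $\rS_b$. Substituting into $\II(\rS_a;\rS_b)=\HH(\rS_a)+\HH(\rS_b)-\HH(\rS_a,\rS_b)$, we get
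\[
\II(\rS_a;\rS_b)\le\sum_{j\ge0}\II(\rS_a;\rX^b_j\mid\rX_{<j},\rX^a_j)+\sum_{j\ge0}\II(\rS_b;\rX^a_j\mid\rX_{<j}).
\]
The labels are independent, so conditioning also on $\rX^b_j$ can only increase the $j$th term of the last sum (Fact~\ref{fact:info}(3)). After this change the two sums are equal by symmetry. Moreover, $(\rX_{<j},\rX^a_j)$ is exactly the collection $\rR_j$ of labels within distance $j$ of $a$. Thus
\[
\II(\rS_a;\rS_b)\le2\sum_{j\ge0}\II(\rS_a;\rX^b_j\mid\rR_j).
\]

The labels at distance exactly $j+1$ from $a$ form $d$ blocks, one per neighbor of $a$, and the block of $b$ is $\rX^b_j$. These blocks are independent of each other and of $\rR_j$. Permuting the branches of the $d-k$ unpinned neighbors of $a$ leaves $\rS_a$ unchanged. So each of their blocks has the same information about $\rS_a$ given $\rR_j$, and Fact~\ref{fact:info}(4) yields
\[
(d-k)\cdot\II(\rS_a;\rX^b_j\mid\rR_j)\le\II(\rS_a;\rR_{j+1}\mid\rR_j).
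\]
By the chain rule, the right sides sum over $j$ to at most $\HH(\rS_a)\le kL$. Since $k\le K-1$ and $d=K^2$,
\[
\II(\rS_a;\rS_b)\le\frac{2kL}{d-k}\le\frac{2L}{K}.\qedhere
\]
\end{proof}

This completes the proof of Lemma~\ref{lem:main}, and with it those of Theorem~\ref{thm:main} and Result~\ref{res:main}.

\appendix

\section{Two Further Forms of the Lower Bound}\label{app:ext}

\subsection{The Tripartite Statement of Assadi and Sundaresan}

Theorem~1 of~\cite{AS25} concerns tripartite graphs with known layers, in a model where an input may specify communication channels besides its edges. The inputs below specify no such channels, so on them that model is the same as ours. The following corollary is thus their theorem, without its assumption that $n$ is large.

\begin{corollary}
For all $n\ge1$ and $r\ge0$, there is a distribution on tripartite graphs with $n$ vertices in each layer on which every deterministic $r$-round protocol with success probability at least $15/16$ has bandwidth $B\ge n^{1/(2\cdot34^r)}/480^2$.
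\end{corollary}
\begin{proof}
Let $x=n^{1/(2\cdot34^r)}$. If $r=0$ or $x\le480^2$, we only need to exclude protocols that do not communicate. Choose uniformly among a fixed triangle and the three graphs obtained by deleting one of its edges, with all other vertices isolated. A vertex that outputs \emph{Yes} on the triangle has the same input in one of the other three graphs, so the success probability is at most $3/4$.

Otherwise, draw $G\sim\mathcal G_{n,r}$. Form the tripartite graph on $[n]\times[3]$ that joins $(u,i)$ to $(v,j)$ whenever $uv$ is an edge of $G$ and $i\ne j$. It has a triangle if and only if $G$ does. Each vertex of $G$ can simulate its three copies with bandwidth $6(B+1)$, so Theorem~\ref{thm:main} gives
\[
r(6B+7)+\log n\ge10^{-4}x^\gamma>x^{\gamma-1},\qquad\text{where }\gamma=\frac{34^r}{2r+2}\ge\max\{8,r+1\}.
\]
If $B<x/480^2$, then $6B+7\le x$. Also $\log n=(4r+4)\gamma\log x\le4\gamma^2x$. So the left side is at most $5\gamma^2x$, which is less than $x^{\gamma-1}$ for $\gamma\ge8$ and $x>480^2$. This is a contradiction.
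\end{proof}

\subsection{Any Constant Advantage}

\begin{corollary}
For every constant $\delta>0$, Result~\ref{res:main} holds with $15/16$ replaced by $1/2+2\delta$.
\end{corollary}
\begin{proof}
Fix $t$ with $(2/3)^t\le\delta$. In Distribution~\ref{dist:hard}, replace $G_\no$ by $t$ disjoint copies of it. Decrease $K$ by a constant factor, keeping $d=K^2$, so that independent labels repeat with probability at most $\delta$. Inequality \eqref{eq:alpha} still holds, as its proof needs only $K\ge2$ and $d=K^2$. With independent labels, a deterministic protocol outputs \emph{Yes} on the $t$ copies with probability
\[
1-(1-\alpha_\no)^t\;\ge\;\min\{1,3\alpha_\no\}-\delta\;\ge\;\alpha_\yes-18\eps-\delta,
\]
where the first step uses that $1-(1-\alpha)^t$ is concave and increasing. If some identity outputs \emph{Yes} when isolated, the success probability is at most $1/2+o(1)$. Otherwise it is at most $1/2+(18\eps+3\delta)/2$. So success probability $1/2+2\delta$ forces $\eps\ge\delta/18$, and hence $L=\Omega(n^{1/(4r+4)})$. Conclude as in the proof of Result~\ref{res:main}.
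\end{proof}

\section{Facts from Information Theory}\label{app:info}

The following facts are standard; see~\cite{CT06}. All variables take finitely many values.

\begin{fact}\label{fact:info}
\begin{enumerate}
\item $\II(\mathsf A;\mathsf B\mid\mathsf C)\le\HH(\mathsf A)\le\log|\mathrm{supp}(\mathsf A)|$.
\item Chain rule: $\II(\mathsf A;\mathsf B,\mathsf D\mid\mathsf C)=\II(\mathsf A;\mathsf D\mid\mathsf C)+\II(\mathsf A;\mathsf B\mid\mathsf C,\mathsf D)$, and all terms are nonnegative.
\item If $\mathsf B$ and $\mathsf D$ are independent given $\mathsf C$, then $\II(\mathsf A;\mathsf B\mid\mathsf C)\le\II(\mathsf A;\mathsf B\mid\mathsf C,\mathsf D)$.
\item If $\mathsf B_1,\dots,\mathsf B_m$ are independent given $\mathsf C$, then $\sum_i\II(\mathsf A;\mathsf B_i\mid\mathsf C)\le\II(\mathsf A;\mathsf B_1,\dots,\mathsf B_m\mid\mathsf C)$.
\end{enumerate}
\end{fact}

\begin{fact}[Pinsker's inequality]\label{fact:pinsker}
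The total variation distance of distributions $\mu$ and $\nu$ equals $1-\sum_x\min\{\mu(x),\nu(x)\}$, which is $\EE_\nu[1-\hat f\,]$ when $\mu=f\nu$. It is at most $\sqrt{\mathbb D(\mu\,\|\,\nu)/2}$, where $\mathbb D$ is the Kullback--Leibler divergence. If $\mu$ is the law of $(\mathsf A,\mathsf B,\mathsf C)$, and $\nu$ draws $\mathsf C$ and then draws $\mathsf A$ and $\mathsf B$ independently from their laws given $\mathsf C$, then $\mathbb D(\mu\,\|\,\nu)=\II(\mathsf A;\mathsf B\mid\mathsf C)$.
\end{fact}

\end{document}
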